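# Approximate Counting Implies Exact Uniform Generation, with Las Vegas and Parallel Generators for Logspace Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jerrum, Valiant and Vazirani proved that a self-reducible problem has a fully polynomial-time randomized approximation scheme (FPRAS) if and only if its solutions can be generated *almost* uniformly. To generate them *exactly* uniformly, they needed a deterministic approximation algorithm. We prove that determinism is unnecessary. Every self-reducible problem with an FPRAS has an exactly uniform generator which, with probability $1-\delta$, halts in time polynomial in the input size and $\log(1/\delta)$. The reduction uses the FPRAS as a black box, extends to weighted solutions, and never resorts to exhaustive search. We also show that no black-box reduction can have a polynomial bound on the time of every run.

For the class RelationNL of relations defined by logspace transducers we obtain more. First, each relation in the class has an exactly uniform Las Vegas generator that always runs in polynomial time and needs no fallible preprocessing. Second, approximate counting and exact generation can be done in polylogarithmic parallel time, for this class and for context-free grammars.

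## 1 Introduction

When a problem has too many solutions to list, one can still try to count them or to draw one at random. Jerrum, Valiant and Vazirani [JVV86] established the basic connection between these tasks: for self-reducible problems, an FPRAS exists exactly when an almost uniform generator does. They also showed that a rejection step removes all error from the generator if the counts are approximated deterministically.

That argument breaks down for an FPRAS. A randomized estimate is occasionally wrong, the generator cannot tell when, and wrong estimates bias the output. Repetition reduces the bias but does not remove it. Exact generators have therefore been built from additional structure, such as coupling from the past [PW96] or an NP oracle [BGP00]. The closest general result we know is due to Göbel, Liu, Manurangsi and Pappik [GLMP24]. They correct an approximate sampler by computing its output distribution in exponential time, with exponentially small probability. This handles Markov chains with a known spectral gap. It does not handle an arbitrary FPRAS, whose output distribution may take far longer to compute than the inverse of its error probability.

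The difficulty is visible in the work of Arenas, Croquevielle, Jayaram and Riveros [ACJR21a]. They gave an FPRAS for #NFA, the problem of counting the words of a given length accepted by a nondeterministic automaton, and hence for every relation in RelationNL. Their generator is exactly uniform only after a preprocessing phase that can fail without notice. They observe that it is unclear how to derive even this guarantee from [JVV86].

In this paper we close the gap in general: **for self-reducible problems, approximate counting and exact uniform generation are equivalent**. The generator does not detect wrong estimates. Instead, it gives back to each solution exactly the probability that wrong estimates took from it. We then apply the same idea to RelationNL in two ways, obtaining a generator with a polynomial bound on every run, and a generator that runs in polylogarithmic parallel time.

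**Organization of the paper.** Section 2 fixes terminology, Section 3 states the results, and Section 4 gives applications. The general theorem is proved in Section 5, the bounded-time generator in Section 6, and the parallel algorithms in Section 7. Section 8 has concluding remarks, and Appendix A proves three intermediate results.

## 2 Preliminaries

### 2.1 Relations and weights

A *$p$-relation* is a polynomial-time decidable relation $R$ in which all solutions of an input $x$ have the same length $n$, polynomial in $|x|$. We assume $n\ge1$. More generally, a *weight function* assigns to each $x$ and each $y\in\{0,1\}^n$ a nonnegative rational $\omega(y)$ computable in polynomial time. We omit $x$ from the notation. A relation is the case of weights $0$ and $1$.

Fix an integer $b\ge0$, polynomial in $|x|$, such that every nonzero weight lies in $[2^{-b},2^b]$. For a prefix $u$, let
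$$Z(u)=\sum_{v\in\{0,1\}^{n-|u|}}\omega(uv),$$
and let $Z$ be the total weight. The *prefix counting problem* asks for $Z(u)$, given $x$ and $u$.

We use one consequence of self-reducibility, as defined in [JVV86] or [ACJR21a]. For a self-reducible relation, $Z(u)$ is a sum of the solution counts of polynomially many instances that can be computed in polynomial time. An FPRAS for such a relation therefore gives one for its prefix counting problem.

### 2.2 Approximate counting and exact generation

An *FPRAS* returns a nonnegative value within a factor $1\pm\varepsilon$ of the answer with probability at least $3/4$, in time polynomial in the input size and $1/\varepsilon$. Taking the median of $O(\log(1/\delta))$ runs lowers the error probability to $\delta$.

An *exact generator* is an algorithm with two properties on every input with $Z>0$:

1. It outputs each $y$ with probability exactly $\omega(y)/Z$.
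2. For every $\delta\in(0,1/2)$, with probability at least $1-\delta$ it halts in time polynomial in $|x|$ and $\log(1/\delta)$.

The algorithm does not receive $\delta$. Every fixed moment of its running time is polynomial in $|x|$.

A *Las Vegas uniform generator* for a relation runs in polynomial time on every run. If there is no solution, it says so. Otherwise it returns **fail** with probability at most $1/2$, and returns all solutions with equal probability.

As in [ACJR21a], algorithms may make random choices with rational probabilities. Fair bits simulate such a choice by rejection, with success probability at least $1/2$ per attempt. Hence only Theorem 3.4 depends on this convention.

### 2.3 Logspace classes

A $p$-relation is in RelationNL if the solutions of each input are the outputs of the accepting runs of a nondeterministic logspace transducer. Their counting functions form the class SpanL [AJ93]. For each input one can construct an NFA whose accepted words of length $n$ are the solutions [ACJR21a]. The construction takes the configuration graph and removes its empty transitions, so it is in NC.

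## 3 Exact generation: our main results

**Theorem 3.1.** *If the prefix counting problem of a weight function has an FPRAS, then the weight function has an exact generator.*

**Corollary 3.2.** *For a self-reducible $p$-relation, the following are equivalent:*

1. *its counting problem has an FPRAS;*
2. *it has a fully polynomial almost uniform generator;*
3. *it has an exact generator.*

*Proof.* The equivalence of (1) and (2) is proved in [JVV86], and Theorem 3.1 shows that (1) implies (3). For (3) implies (2), stop the exact generator at its time bound for $\delta=\varepsilon2^{-n-1}$, and discard any output that is not a solution. Each solution then has probability between $1/Z-\delta$ and $1/Z$. ∎

An exact generator has rare long runs. For black-box reductions this cannot be avoided.

**Proposition 3.3.** *Consider an algorithm that accesses a nonempty set $L\subseteq\{0,1\}^n$ only through membership queries and calls to a randomized approximate counter for prefixes, and that always stops after $q$ queries and calls. Suppose that, for every $L$ and every counter with the FPRAS guarantee, it fails with probability at most $1/2$ and otherwise returns a uniform element of $L$. Then $q\ge(2^n-1)/4$.*

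The proof is in Appendix A.1. For logspace classes, the structure of automata lets us get around this bound.

**Theorem 3.4.** *Every relation in* RelationNL *has a Las Vegas uniform generator.*

The known FPRASs for #NFA [ACJR21a, dCM25] and for context-free grammars [MdC24] are stated as sequential algorithms. Counting runs or parse trees is in NC, and can even be approximated in AC$^1$ [CHW26], but those quantities count a word with its multiplicity. Our last result concerns distinct words.

**Theorem 3.5.** *Let the input, of size $s$, be an NFA or a context-free grammar in Chomsky normal form, together with a length $n$ in unary.*

1. *The number of words of length $n$ in its language has an FPRAS that uses $\mathrm{poly}(s,1/\varepsilon)$ processors and $\mathrm{polylog}(s/\varepsilon)$ time.*
2. *These words have an exact generator that uses $\mathrm{poly}(s)$ processors and, with probability at least $1-\delta$, halts in time $\mathrm{polylog}(s/\delta)$.*

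*Both statements also hold for every relation in* RelationNL*. In particular, every function in* SpanL *can be approximated in* RNC*.*

## 4 Applications of the Main Results

### 4.1 Query answering

It is shown in [ACJR21a] that three evaluation problems belong to RelationNL: functional extended variable-set automata over documents, paths of a given length matching a regular path query, and nondeterministic OBDDs. Theorems 3.4 and 3.5 apply to all three.

Counting the answers to conjunctive queries of bounded hypertree width has an FPRAS [ACJR21b]. A prefix of an encoded answer restricts each output variable to a set of values. Unary atoms express these restrictions without increasing the width, so Theorem 3.1 gives the following.

**Corollary 4.1.** *The answers to conjunctive queries of bounded hypertree width have an exact generator, with the query as part of the input.*

### 4.2 Matchings, matroids and network reliability

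FPRASs were recently given for perfect matchings in general graphs [OAI26a, LM26], for common bases of two matroids given by independence oracles [OAI26b], and for two-terminal reliability [FFG26]. Fixing the first coordinates of a solution yields another instance of the same problem. One deletes edges and matched vertices, takes minors, or deletes arcs and makes others certain, respectively.

**Corollary 4.2.** *There are exact generators for the perfect matchings of a graph, for the common bases of two matroids, and for a random subgraph with independent rational arc probabilities conditioned on containing a path from a given source to a given target.*

Nothing about the inner workings of those algorithms is needed.

## 5 Every FPRAS for Prefix Counting Yields an Exact Generator

Throughout this section, assume $Z>0$ and put $K=n+2b$.

### 5.1 An overview of the algorithmic techniques

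Suppose we propose $y$ with a known probability $P(y)$ and give it the score $W=\omega(y)/P(y)$. Accepting with probability $W/B$ outputs $y$ with probability $\omega(y)/B$, provided $W\le B$. This is the rejection step of [JVV86].

With an FPRAS, both $W$ and $B$ are random, and sometimes $W>B$. If we reject in that case, $y$ loses a fraction $d$ of its probability, where $d$ depends on $y$ and $B$.

We cannot compute $d$, but we can flip a coin of bias $d$ by scoring $y$ again. A truncated geometric series then reduces the loss to $d^K$. We choose $B$ so that the remaining loss requires $K$ independent events, each unlikely and each observable. A Bernoulli factory doubles the probability of each event. The resulting factor $2^K$ pays for guessing $y$ blindly among all $2^n$ strings, and so a second branch of the algorithm can restore the loss exactly.

Bernoulli factories go back to Keane and O'Brien [KO94], and fast doubling to Nacu and Peres [NP05]. Lee, Doucet and Łatuszyński [LDŁ14] used factories for exact sampling when a suitable bound is known in advance. Here the bound $B$ is random and may be wrong.

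### 5.2 Scored proposals

**Definition 5.1.** A *scored proposal* for $\omega$ consists of three randomized procedures.

- **Propose** returns a string $Y$ and a rational $W\ge0$, with $W=0$ whenever $\omega(Y)=0$.
- **Score**$(y)$, defined when $\omega(y)>0$, returns a positive rational.
- **Bound** returns a rational that is at least $2^{-b}$.

For every $y$ with $\omega(y)>0$, they must satisfy:

- **(P1)** $\mathbb E\big[W\,\mathbf 1[Y=y]\,\varphi(W)\big]=\omega(y)\,\mathbb E\big[\varphi(\mathbf{Score}(y))\big]$ for every nonnegative function $\varphi$.
- **(P2)** $\Pr[\mathbf{Score}(y)>64Z]\le1/32$.
- **(P3)** $\Pr[64Z\le\mathbf{Bound}\le256Z]\ge1-1/(32K)$.

All calls use fresh randomness.

**Proposition 5.2.** *An FPRAS for prefix counting gives a scored proposal whose procedures run in polynomial time.*

*Proof.* Let $\eta=1/(8n)$ and $\tau=\eta2^{-b}$. For each prefix $u$, let $\hat Z(u)$ be an independent estimate of $Z(u)$ with relative error $\eta$ and error probability $1/(64n)$. Estimates are computed only when needed. Starting from the empty prefix, **Propose** extends $u$ by the letter $a$ with probability
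$$\frac{\hat Z(ua)+\tau}{\hat Z(u0)+\hat Z(u1)+2\tau}.$$
Let $P(y)$ be the product of these probabilities along $y$. It is positive whatever the estimates are.

**Propose** returns the string $Y$ that it reaches, with $W=\omega(Y)/P(Y)$. **Score**$(y)$ computes fresh estimates along $y$ and returns $\omega(y)/P(y)$. Conditioned on all the estimates, the left side of (P1) equals
$$P(y)\cdot\frac{\omega(y)}{P(y)}\cdot\varphi\!\left(\frac{\omega(y)}{P(y)}\right).$$
Taking expectations proves (P1).

With probability at least $31/32$, the $2n$ estimates used along $y$ are all accurate. Every prefix $u$ of $y$ has $Z(u)\ge2^{-b}$, so $2\tau\le2\eta Z(u)$. Hence each factor of $P(y)$ is at least
$$\frac{1-\eta}{1+3\eta}\cdot\frac{Z(ua)}{Z(u)}\ \ge\ (1-4\eta)\frac{Z(ua)}{Z(u)}.$$
The product telescopes to give $P(y)\ge\omega(y)/(2Z)$. The score is then at most $2Z$, which proves (P2).

Finally, **Bound** returns $\max(2^{-b},128\hat Z)$, where $\hat Z$ is within a factor $2$ of $Z$ with probability at least $1-1/(32K)$. ∎

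### 5.3 Doubling the probability of an unlikely outcome

The next lemma is a version of Huber's linear Bernoulli factory [Hub16, Hub17] that also returns a witness. We prove it in Appendix A.2.

**Lemma 5.3.** *Let $E$ be a repeatable random experiment. Suppose its successful outcomes can be recognized and have total probability $p\le1/16$, where $p$ is unknown. There is a procedure **Double**$(E)$ that returns each successful outcome $o$ with probability exactly $2\Pr[E=o]$, and otherwise fails. For every $\lambda\ge1$, with probability at least $1-2e^{-\lambda}$ it halts within $O(\lambda^4)$ runs of $E$ and elementary steps.*

For $y$ with $\omega(y)>0$, let $E_y$ be the experiment that draws $W\leftarrow\mathbf{Score}(y)$ and $B\leftarrow\mathbf{Bound}$ independently. Its outcome $(W,B)$ is successful if $W>B$. Success requires $W>64Z$ or $B<64Z$, so by (P2) and (P3) it has probability at most $1/16$. Thus the lemma applies to $E_y$.

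### 5.4 The main algorithm, its correctness and its complexity

The generator repeats the following trial, independently, until one produces an output.

> **Algorithm 1 (one trial).** Run one of two branches, each with probability $1/2$.
>
> **Branch I.**
> 1. Call **Bound** $K$ times, and let $B$ be the largest value.
> 2. Let $(Y,W)\leftarrow\mathbf{Propose}$. Fail if $W=0$ or $W>B$.
> 3. Choose $k$ uniformly from $\{0,\dots,K-1\}$ and call **Score**$(Y)$ $k$ times. Fail if any value is at most $B$.
> 4. Output $Y$ with probability $W/B$. Otherwise fail.
>
> **Branch II.**
> 1. Choose $y$ uniformly from $\{0,1\}^n$. Fail if $\omega(y)=0$.
> 2. Call **Double**$(E_y)$ $K$ times. Fail if any call fails. Otherwise let $(W_1,B_1),\dots,(W_K,B_K)$ be the results.
> 3. Let $B=\max_jB_j$. Fail unless $\min_jW_j>B$.
> 4. Output $y$ with probability $2^{n-K}\omega(y)/(KB)$. Otherwise fail.

The last probability is at most $1/K$, because $\omega(y)\le2^b$, $B\ge2^{-b}$ and $K=n+2b$.

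**Proposition 5.4.** *Let $B$ be distributed as the maximum of $K$ independent calls to **Bound**. A trial outputs each $y$ with probability*
$$\frac{\omega(y)}{2K}\,\mathbb E\!\left[\frac1B\right].$$
*It produces an output with probability at least $1/(1024K)$.*

*Proof.* Strings of weight zero are never output. Fix $y$ with $\omega(y)>0$. For a number $t$, write $d(t)=\Pr[\mathbf{Score}(y)>t]$.

Consider Branch I, conditioned on $B$. Apply (P1) with $\varphi(w)=\mathbf 1[w\le B]/B$. It shows that $Y=y$ and Steps 2 and 4 both pass with probability $\omega(y)(1-d(B))/B$. Given $Y=y$, Step 3 passes independently, with probability $\frac1K\sum_{k<K}d(B)^k$. Multiplying and then averaging over $B$, Branch I outputs $y$ with probability
$$\frac{\omega(y)}K\,\mathbb E\!\left[\frac{1-d(B)^K}{B}\right].\tag{1}$$

Now consider Branch II. The condition $\min_jW_j>\max_jB_j$ implies that every pair $(W_j,B_j)$ is a successful outcome of $E_y$. By Lemma 5.3, Step 2 produces each tuple satisfying this condition with exactly $2^K$ times the probability that $K$ ordinary runs of $E_y$ would produce it. So Branch II outputs $y$ with probability
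$$2^{-n}\cdot2^K\cdot\mathbb E\!\left[\mathbf 1\big[\min_jW_j>B\big]\,\frac{2^{n-K}\omega(y)}{KB}\right],$$
where the expectation is over ordinary runs. In those runs the $W_j$ are independent of each other and of $B$. The expression therefore equals
$$\frac{\omega(y)}K\,\mathbb E\!\left[\frac{d(B)^K}{B}\right].\tag{2}$$

The average of (1) and (2) is the stated probability. By (P3) and a union bound, $B\le256Z$ with probability at least $31/32$. Summing over $y$, a trial has an output with probability at least $(31/32)/(512K)\ge1/(1024K)$. ∎

**Proof of Theorem 3.1.** Use the scored proposal of Proposition 5.2. Each trial halts with probability one, and its output probabilities are proportional to $\omega$. The first output of a sequence of independent trials therefore has distribution exactly $\omega/Z$.

For the running time, put $t=\lceil1024K\ln(2/\delta)\rceil$. The first $t$ trials all fail with probability at most $\delta/2$. They make at most $tK$ calls to **Double**. Apply Lemma 5.3 with $\lambda=\ln(4tK/\delta)$. Except with probability $\delta/2$, each of these calls takes $O(\lambda^4)$ steps and runs of its experiment. All remaining work is polynomial per trial. ∎

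## 6 A Las Vegas Uniform Generator for the Class RelationNL

We now prove Theorem 3.4. The generator again has a branch that restores lost probability. This time the rare events are deviations of samples drawn from explicit distributions. We can reach them in bounded time by changing the sampling distribution, so no factory is needed.

Fix an NFA with $m$ states, initial set $I$ and transition function $\Delta$. Let $L$ be its set of accepted words of length $n$. Emptiness is decidable in polynomial time, so assume $L\ne\emptyset$. Put $\gamma=1/(2n)$, and let $M$ be the least power of two that is at least $16n^3$.

### 6.1 Weighted sets of suffixes

For a word $v$, let $T(v)$ be the set of states from which $v$ is accepted. For a weighting $\nu$ of words and a set $S$ of states, write
$$\nu[S]=\sum_{v:\ T(v)\cap S\ne\emptyset}\nu(v).$$

We construct weightings $\nu_n,\nu_{n-1},\dots,\nu_0$ by sensitivity sampling [LS10], where $\nu_i$ weights words of length $n-i$. The weighting $\nu_n$ gives weight $1$ to the empty word. Given $\nu_{i+1}$, define $\bar\nu_i(av)=\nu_{i+1}(v)$ for both letters $a$. Then
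$$\bar\nu_i[S]=\nu_{i+1}[\Delta(S,0)]+\nu_{i+1}[\Delta(S,1)].\tag{3}$$

For each $v$ with $\bar\nu_i(v)>0$ and $T(v)\ne\emptyset$, let $w(v)$ be the largest power of two not exceeding $\min_{q\in T(v)}\bar\nu_i[\{q\}]$, and set
$$\pi(v)=\frac{\bar\nu_i(v)}{2m\,w(v)}.$$
The words whose minimum is attained at a given state $q$ contribute at most $1/m$ to $\sum_v\pi(v)$. So the sum is at most $1$, and we give the remaining probability to a blank outcome. Make $2mM$ independent draws from $\pi$. Each draw of $v$ adds $w(v)/M$ to $\nu_i(v)$.

Given the earlier layers, $\nu_i(v)$ has mean $\bar\nu_i(v)$ whenever $T(v)\neq\emptyset$. By induction,
$$\mathbb E\,\nu_0[I]=|L|.\tag{4}$$
On every run, $\nu_i$ has at most $2mM$ words in its support. Its weights are integer multiples of $M^{-(n-i)}$, and they total at most $(4m)^{n-i}$. The construction therefore takes polynomial time.

### 6.2 The proposal and its losses

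Given the weightings, start from $S_0=I$. At step $i=0,\dots,n-1$, choose the letter $a$ with probability $\nu_{i+1}[\Delta(S_i,a)]/\bar\nu_i[S_i]$, and set $S_{i+1}=\Delta(S_i,a)$. Fail if the denominator is zero. By (3) this is a valid distribution, and any word it produces lies in $L$. Let $P(y)$ be the probability of producing $y$, and put
$$\kappa=\frac1{2\max(1,\nu_0[I])}.$$

Fix $y\in L$, with its state sets $S_0,\dots,S_n$. Call layer $i$ *bad for $y$* if $\nu_i[S_i]<(1-\gamma)\bar\nu_i[S_i]$.

**Lemma 6.1.** *If no layer is bad for $y$, then $P(y)\ge\kappa$.*

*Proof.* We have $\nu_n[S_n]=1$, and $\bar\nu_i[S_i]\ge\nu_{i+1}[S_{i+1}]$ by (3). Downward induction shows that all the quantities below are positive. Hence
$$P(y)=\frac1{\nu_0[I]}\prod_{i=0}^{n-1}\frac{\nu_i[S_i]}{\bar\nu_i[S_i]}\ \ge\ \frac{(1-\gamma)^n}{\nu_0[I]}\ \ge\ \kappa.\qquad∎$$

Suppose now that $\bar\nu_i[S_i]>0$. For a possible draw $v$ at layer $i$, let $\xi(v)=w(v)/\bar\nu_i[S_i]$ if $T(v)$ meets $S_i$. Let $\xi(v)=0$ otherwise, including for the blank. Then $0\le\xi\le1$, and $\xi$ has mean $1/(2m)$ under $\pi$. If $\xi_1,\dots,\xi_{2mM}$ are its values on the draws, layer $i$ is bad exactly when $\sum_j\xi_j<(1-\gamma)M$.

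Define the *tilted distribution* $\pi'$, and the likelihood ratio $\Lambda$ of the draws under $\pi$ relative to $\pi'$, by
$$\pi'(v)=\pi(v)\,\frac{1-\gamma\xi(v)}{1-\gamma/(2m)},\qquad\Lambda=\prod_{j=1}^{2mM}\frac{1-\gamma/(2m)}{1-\gamma\xi_j}.$$

**Lemma 6.2.** *If layer $i$ is bad for $y$, then $n2^n\Lambda\le1$.*

*Proof.* By convexity, $1-\gamma\xi\ge(1-\gamma)^\xi$ for $\xi\in[0,1]$. Also $\gamma+(1-\gamma)\ln(1-\gamma)\ge\gamma^2/2$. Therefore
$$\Lambda\le e^{-\gamma M}(1-\gamma)^{-(1-\gamma)M}\le e^{-M\gamma^2/2}\le e^{-2n}\le\frac1{n2^n}.\qquad∎$$

### 6.3 The generator

> **Algorithm 2 (one trial).** Run one of two branches, each with probability $1/2$.
>
> **Branch I.** Construct the weightings and propose a word $Y$. Output it with probability $\min(1,\kappa/P(Y))$.
>
> **Branch II.**
> 1. Choose $y\in\{0,1\}^n$ and $i\in\{0,\dots,n-1\}$ uniformly. Fail if $y\notin L$.
> 2. Construct the weightings, but draw from $\pi'$ at layer $i$. Fail if $\bar\nu_i[S_i]=0$.
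> 3. If $i$ is the largest layer that is bad for $y$, output $y$ with probability $n2^n\Lambda\cdot\max(0,\kappa-P(y))$.
>
> A trial that produces no output fails.

**Proof of Theorem 3.4.** The probability in Step 3 is at most $1$ by Lemma 6.2, and every step takes polynomial time. Fix $y\in L$. All expectations below refer to the untilted construction.

Branch I outputs $y$ with probability $\mathbb E\min(P(y),\kappa)$. In Branch II, the factor $\Lambda$ undoes the tilt, and $n2^n$ cancels the probability of choosing $(y,i)$. That branch outputs $y$ with probability
$$\sum_i\mathbb E\big[\mathbf 1[i\text{ is the largest bad layer}]\,\max(0,\kappa-P(y))\big]=\mathbb E\max(0,\kappa-P(y)),$$
where the equality follows from Lemma 6.1.

A trial thus outputs $y$ with probability $\mathbb E[\kappa]/2$, which does not depend on $y$. By (4) and Jensen's inequality,
$$\mathbb E[\kappa]\ge\frac1{2(1+|L|)}\ge\frac1{4|L|}.$$
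So a trial succeeds with probability at least $1/8$. Run six trials and return the first output. They all fail with probability less than $1/2$. ∎

## 7 Counting and Exact Generation in Polylogarithmic Parallel Time

We prove Theorem 3.5 by constructing a scored proposal from a shallow circuit.

The construction combines known ideas. Balanced circuits were used for this counting problem by Gore et al. [GJKSM97]. Canonical derivations, and the substitution argument in Lemma 7.3, are those of Meel and de Colnet [MdC24]. The sampling scheme is divide-and-conquer sequential Monte Carlo [LJN+17], and the planted run is the conditional run of [ADH10]. Exact generation requires a bound on the planted run for *every* word, and the same bound controls the variance.

### 7.1 Balanced circuits

A *circuit* is a directed acyclic graph with a root $r$. Each node $u$ has a nonempty *scope* $X_u\subseteq\{1,\dots,n\}$ and a language $L_u\subseteq\{0,1\}^{X_u}$. The root has full scope.

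A leaf has a scope of size one, and its language is a single letter. Every other node has an ordered list of *terms*. A term consists of at most three children whose scopes partition $X_u$, and it denotes the product of their languages. The language $L_u$ is the union of the terms of $u$.

**Lemma 7.1.** *Given an NFA or a grammar in Chomsky normal form, and $n$ in unary, one can construct in* NC *a circuit of polynomial size and height $h=O(\log n)$ whose root language $L$ is the set of words of length $n$ in the given language.*

This is the usual balancing of parse trees [Ruz80]; Appendix A.3 gives the construction. Assume $L\ne\emptyset$. One bottom-up pass removes the nodes and terms with empty languages.

For $x\in L_u$, write $x_v$ for the restriction of $x$ to $X_v$, and let $t(u,x)$ be the first term of $u$ that contains $x$. Following these terms recursively gives the *canonical derivation* $D(u,x)$. It is a tree with at most $N=n(h+1)$ distinct nodes.

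### 7.2 The algorithm

Fix $\beta\in(0,1]$ and put $M=\lceil4N/\beta\rceil$. Process the nodes from the bottom up. At a leaf, $\bar\mu_u$ gives weight $1$ to its letter. At any other node, for $x\in L_u$, set
$$\bar\mu_u(x)=\prod_{v\in t(u,x)}\mu_v(x_v).$$
Let $Z_u=\sum_x\bar\mu_u(x)$. If $u\ne r$, make $M$ independent draws from $\bar\mu_u/Z_u$, and let each draw of $x$ add $Z_u/M$ to $\mu_u(x)$. If $Z_u=0$, set $\mu_u=0$. The estimate of $|L|$ is $Z_r$.

To list $\bar\mu_u$, try the at most $M^3$ combinations of sampled words for each term, and evaluate the circuit to check whether that term is the first containing the word. All weights are integer multiples of $M^{-N}$ and are at most exponential in the input size. Nodes of equal height are processed in parallel. A run therefore uses $\mathrm{poly}(s,M)$ processors and $\mathrm{polylog}(sM)$ time.

For $y\in L$, the *run planted at $y$* differs in one respect: at each node $v\in D(r,y)$ other than $r$, the first draw is forced to be $y_v$. Write $\mathbb E^y$ for expectation in this run.

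**Lemma 7.2.** *For every nonnegative function $\varphi$,*
$$\mathbb E[\bar\mu_r(y)\,\varphi(Z_r)]=\mathbb E^y[\varphi(Z_r)].$$

*Proof.* In the planted run, $\bar\mu_v(y_v)>0$ for every $v\in D(r,y)$, by induction. Condition on the draws below such a node $v\neq r$. Forcing one draw to be $y_v$ multiplies the probability of each multiset of draws by the fraction of its entries equal to $y_v$, divided by $\bar\mu_v(y_v)/Z_v$. This factor is $\mu_v(y_v)/\bar\mu_v(y_v)$.

Each denominator is the product of the numerators at the children of $v$ in the derivation, or is $1$ at a leaf. The product of all the factors therefore telescopes to $\bar\mu_r(y)$. This is the density of the planted run with respect to the ordinary run. ∎

**Lemma 7.3.** *For every $y\in L$ and every node $u$, we have $\mathbb E^y[Z_u]\le(1+\beta)|L_u|$.*

*Proof.* We use induction on the height. The claim is clear at leaves. Put $z_v=\mathbb E^y[Z_v]$. By the sampling rule,
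$$\mathbb E^y[\mu_v(x)]\le\mathbb E^y[\bar\mu_v(x)]+\mathbf 1[v\in D(r,y),\ x=y_v]\,\frac{z_v}M.$$
The children in a term have disjoint scopes, so they have no common descendant. Their weightings are therefore independent, also in the planted run. Expanding along $D(u,x)$ gives
$$\mathbb E^y[\bar\mu_u(x)]\le\sum_A\ \prod_{v\in A}\frac{z_v}M.\tag{5}$$
Here $A$ ranges over the sets of nodes with pairwise disjoint scopes, including the empty set, such that each $v\in A$ lies in both $D(u,x)\setminus\{u\}$ and $D(r,y)$ and satisfies $x_v=y_v$.

Fix $A$, and consider the words $x\in L_u$ for which $A$ occurs in (5). In such a word, each $x_v$ with $v\in A$ can be replaced by any word of $L_v$, and the result remains in $L_u$. Two such words $x$ agree on the scopes in $A$, so they differ elsewhere, and their replacements form disjoint sets. Hence there are at most $|L_u|/\prod_{v\in A}|L_v|$ of them.

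Sum (5) over $x$, and use the induction hypothesis $z_v\le2|L_v|$. Since $A\subseteq D(r,y)$,
$$z_u\le|L_u|\left(1+\frac2M\right)^N\le e^{\beta/2}|L_u|\le(1+\beta)|L_u|.\qquad∎$$

**Proof of Theorem 3.5.** Sum Lemma 7.2 over $y\in L$, first with $\varphi=1$ and then with $\varphi(w)=w$. Together with Lemma 7.3, this gives
$$\mathbb E[Z_r]=|L|,\qquad\mathbb E[Z_r^2]\le(1+\beta)|L|^2.$$
Taking $\beta=\varepsilon^2/4$ and applying Chebyshev's inequality proves part (1).

For part (2), let $\omega$ be the indicator of $L$, so that $b=0$ and $K=n$. Define a scored proposal as follows.

- **Propose** performs an ordinary run with $\beta=1$. It returns $W=Z_r$ and, if $W>0$, a word $Y$ drawn from $\bar\mu_r/Z_r$.
- **Score**$(y)$ returns $Z_r$ from a run with $\beta=1$ planted at $y$.
- **Bound** is defined as in Proposition 5.2, using the FPRAS of part (1).

Lemma 7.2 gives (P1). Lemma 7.3 and Markov's inequality give (P2).

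Run Algorithm 1 in rounds of $1024K$ parallel trials. Wait until all trials of a round have finished, and return the output of the successful trial with the least index, if there is one. This has the same distribution as running the trials in sequence.

Each round succeeds with probability at least $1-1/e$, so $O(\log(1/\delta))$ rounds suffice except with probability $\delta/2$. Within a trial, the calls in each step are made in parallel. By Lemma 5.3, except with probability $\delta/2$, every call to **Double** in these rounds takes $\mathrm{polylog}(s/\delta)$ steps. Each step takes polylogarithmic time.

The statements for RelationNL follow from the NC reduction in Section 2.3. ∎

## 8 Concluding Remarks

For self-reducible problems, exact uniform generation is no harder than approximate counting, provided the time bound may fail with small probability. Proposition 3.3 shows that black-box reductions need this proviso, and Theorem 3.4 removes it for logspace classes. We do not know whether it can also be removed for context-free grammars or for perfect matchings. We have not optimized the polynomials in our bounds.

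Our results do not derandomize #NFA. All our counting algorithms are randomized, and an exact generator does not certify an estimate of the count. Whether #NFA has a deterministic approximation scheme, even in quasi-polynomial time, is left open.

## A Proofs of Intermediate Results

### A.1 Proof of Proposition 3.3

Run the algorithm on $L_0=\{0^n\}$ with an exact counter. It outputs $0^n$ with probability at least $1/2$, and outputs no other word. By averaging, some $z\ne0^n$ is submitted as a membership query with probability at most $\alpha=q/(2^n-1)$.

Now let $L=\{0^n,z\}$. Consider the counter that, independently on each call, gives the exact answer for $L_0$ with probability $\theta$ and the exact answer for $L$ otherwise. For $\theta\le1/4$ it satisfies the FPRAS guarantee for $L$.

Since there are at most $q$ calls, the difference $\Pr[\text{output }0^n]-\Pr[\text{output }z]$ is a polynomial in $\theta$. It vanishes on $[0,1/4]$, so it also vanishes at $\theta=1$.

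At $\theta=1$, the run agrees with the run on $L_0$ until membership of $z$ is queried. It therefore outputs $0^n$ with probability at least $1/2-\alpha$, and $z$ with probability at most $\alpha$. Hence $\alpha\ge1/4$. ∎

### A.2 Proof of Lemma 5.3

For $k\ge1$, put $c_k=4-2/k$ and $\ell_k=(k+1)^3$. Then $2\le c_k<4$ and $c_kp\le1/4$. The procedure keeps a pair $(k,i)$, initially $(1,1)$, and repeats the first applicable rule.

1. If $i=0$, return the first successful outcome seen.
2. If $i=\ell_k$, increase $k$ by one with probability $(c_k/c_{k+1})^{\ell_k}$, and otherwise fail. This uses $\ell_k$ coins of bias $c_k/c_{k+1}$.
3. Otherwise, with probability $1/(1+c_k)$, increase $i$ by one. With the remaining probability, run $E$, and decrease $i$ by one if the outcome is successful.

*Running time.* We have $c_k/c_{k+1}\le1-1/(2(k+1)^2)$. So rule 2 lets the procedure leave phase $k$ with probability at most $e^{-(k+1)/2}$. For $k^*=\lceil2\lambda\rceil$, it passes phase $k^*$ with probability at most $e^{-\lambda}$. Until then, $i\le\ell_{k^*}$.

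Each use of rule 3 changes $i$ by at most one, with expected change $(1-c_kp)/(1+c_k)\ge3/20$. Let $t=\lceil\max(20\ell_{k^*},800\lambda)\rceil$. If the procedure uses rule 3 $t$ times without passing phase $k^*$, the sum of these changes falls at least $t/10$ below the sum of their conditional means. By Azuma's inequality, this has probability at most $e^{-t/800}\le e^{-\lambda}$.

Outside these two events, rule 3 is used $O(\lambda^3)$ times and rule 2 uses $O(\lambda^4)$ coins. In particular, the procedure halts with probability one.

*Output distribution.* If $p=0$, nothing is ever returned, so assume $p>0$. Let $\Phi=(c_kp)^i$, and set $\Phi=0$ after a failure. Rule 2 preserves the expectation of $\Phi$ by its definition. With $c=c_k$, rule 3 multiplies the expectation by
$$\frac{cp}{1+c}+\frac c{1+c}\left(\frac p{cp}+1-p\right)=1.$$
So $\Phi$ is a martingale with values in $[0,1]$. It starts at $2p$, and it ends at $1$ if an outcome is returned and at $0$ otherwise. An outcome is therefore returned with probability $2p$.

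Reaching $i=0$ requires at least one success. The control flow depends only on the internal coins and on which runs of $E$ succeed. Conditioned on that information, the first successful outcome has the distribution of $E$ given success. Hence a successful outcome $o$ is returned with probability $2p\cdot\Pr[E=o]/p=2\Pr[E=o]$. ∎

### A.3 Proof of Lemma 7.1

An NFA converts directly to Chomsky normal form, with a nonterminal for each state and each letter, and one start symbol. So consider a grammar in this form. Besides the leaves, the circuit has two kinds of nodes, indexed by nonterminals and by nonempty intervals of positions.

- The *complete node* $[A,I]$ has scope $I$. Its language consists of the words derivable from $A$.
- For $J\subsetneq I$, the *gapped node* $[A,I;B,J]$ has scope $I\setminus J$. Its language consists of the pairs $(x,z)$, placed to the left and right of $J$, such that $A\Rightarrow^*xBz$.

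In the terms below, a symbol $[A,I;B,I]$ is allowed only when $A=B$, and it is then omitted.

If $|I|=1$, the terms of $[A,I]$ are the leaves for the letters $a$ with a rule $A\to a$.

If $|I|=d\ge2$, the terms of $[A,I]$ are
$$[A,I;C,J]\times[D,J_1]\times[E,J_2].$$
Here $C\to DE$ is a rule, $J\subseteq I$ is the concatenation of $J_1$ and $J_2$, and $|J_1|,|J_2|\le d/2<|J|$. Every parse tree is covered by some term: take its lowest node that spans more than $d/2$ positions.

If $|I\setminus J|=d$, the terms of $[A,I;B,J]$ are
$$[A,I;C,J']\times[D,J'\setminus J'']\times[E,J'';B,J].$$
Here $J\subseteq J''\subsetneq J'\subseteq I$, and both $|I\setminus J'|$ and $|J''\setminus J|$ are at most $d/2$. In addition, either $J''$ is a prefix of $J'$ and $C\to ED$ is a rule, or $J''$ is a suffix of $J'$ and $C\to DE$ is a rule. Every derivation is covered by some term: on the path from $A$ to the gap, take the last node whose interval $J'$ satisfies $|I\setminus J'|\le d/2$.

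Conversely, each term describes valid derivations, so all nodes have the stated languages. The root is the complete node for the start symbol and the full interval.

A child of a complete node with $d\ge2$ has a scope of size at most $d/2$. A child of a gapped node either has a scope of size at most $d/2$ or is a complete node. Hence the height is at most $2\log_2n+2$. There are polynomially many nodes and terms, and the conditions defining them can all be checked in parallel. ∎
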